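\documentclass[10pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bp}{\mathbf p}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{The ground state energy of the dilute Bose--Hubbard gas to order $\rho^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bosons on a three-dimensional Bravais lattice with nonnegative finite-range hopping and on-site repulsion $U\in(0,\infty]$. We prove that the ground state energy per site in the thermodynamic limit satisfies, as $\rho\to0$,
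$$e_0(\rho)=4\pi\fa\rho^2\Big(1+\frac{128}{15\sqrt\pi}Y^{1/2}+8\Big(\frac{4\pi}3-\sqrt3\Big)Y\ln Y+\mathcal C\,Y+o(Y)\Big),\qquad Y=\frac{\rho\fa^3}{m^2}.$$
Here $\fa$ is the lattice scattering length and $m$ is determined by the effective mass tensor. Up to an absolute constant, $\mathcal C$ is given by the two- and three-body problems. In particular, the Lee--Huang--Yang and Wu corrections hold with matching upper and lower bounds. The proof rests on the half-plane property of the generating polynomial of the ground state.
\end{abstract}
\maketitle

\section{Introduction}

The energy density of a dilute Bose gas in $\R^3$ with scattering length $\fa$ is predicted to be
\begin{equation}\label{cont}
4\pi\fa\rho^2\Big(1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho\fa^3\ln(\rho\fa^3)+\mathcal C\rho\fa^3+\dots\Big).
\end{equation}
The second term is due to Lee, Huang and Yang \cite{LHY} and the third to Wu \cite{Wu} (see also \cite{HP}). According to Braaten and Nieto \cite{BN} and Tan \cite{Tan}, the coefficient $\mathcal C$ is a universal number plus two- and three-body scattering parameters.

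The first term was proved by Dyson \cite{Dy} and by Lieb and Yngvason \cite{LY}. For the second, the upper bound is due to Yau and Yin \cite{YY} and the lower bound to Fournais and Solovej \cite{FS}. The upper bound has recently been extended to hard spheres and to general repulsive potentials \cite{BBCOS}. Wu's term was established in the Gross--Pitaevskii regime in \cite{COSS}. In the thermodynamic limit it was obtained as an upper bound by Brooks, Oldenburg, Saint Aubin and Schlein \cite{BOSS}. We know of no matching lower bound, and of no proof of the fourth term in that limit.

The lattice problem was taken up by Mokrza\'nski, Napi\'orkowski and Wojtkiewicz \cite{MNW}. For the Bose--Hubbard model on a Bravais lattice with finite repulsion they proved $e_0(\rho)=4\pi\fa\rho^2(1+O(\rho^{1/6}))$. Their upper bound has relative error $O(\rho^{1/2})$. For nearest neighbor hopping on the cubic lattice they also indicate a lower bound with relative error $O(\rho^{1/2}|\ln\rho|)$ and a Lee--Huang--Yang upper bound at weak coupling. They expected the higher order terms to depend on the dispersion relation.

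In this paper we prove the lattice version of all four terms of \eqref{cont}, for every strength of the repulsion. This includes hard-core bosons, that is, the spin-$\frac12$ XY model. The Lee--Huang--Yang and Wu terms turn out to depend only on $\fa$ and on the determinant of the effective mass tensor. Finer properties of the hopping enter at order $\rho^3$.

We use neither trial states nor localization. Following Lieb \cite{Lieb}, we regard the ground state itself, rather than its square, as a probability density. Its cumulants obey an exact hierarchy of coupled cluster type \cite{CK}. Lieb closed the corresponding hierarchy by a factorization ansatz. The simplest resulting equation is known to give the Lee--Huang--Yang term \cite{CJL,BJ}, but the ansatz is not justified in those works. We control the hierarchy by using that the generating polynomial of the ground state is stable, which bounds all cumulants uniformly in the volume.

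Preservation of zero-free regions by semigroups is an established idea. It underlies the quantum Lee--Yang theorems \cite{As,SF} and the work of Borcea, Br\"and\'en and Liggett on the exclusion process \cite{BBL}. See \cite{BB} for the general theory and \cite{WBGL,RT,Wei} for recent results on ground states, spectral gaps and generators. We claim no novelty for Lemma \ref{lem:flow}, whose main step goes back to Laguerre. Our contribution is the derivation of the dilute expansion from it. That lemma uses that the interaction is on-site, and we make no claim about other potentials or about the continuum.

Section \ref{sec:model} states the theorem and reduces it to two propositions. Section \ref{sec:stable} contains the a priori bounds. The propositions are proved in Sections \ref{sec:small} and \ref{sec:large}, and the latter ends with the proof of the theorem. Some lattice integrals are evaluated in the Appendix.

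\section{The model and the main result}\label{sec:model}

Let $\Lambda=A\Z^3$ be a Bravais lattice. The hopping amplitudes form an even function $t\colon\Lambda\to[0,\infty)$ with $t(0)=0$. We assume that its support is finite and generates the group $\Lambda$. This covers the setting of \cite{MNW}. The Laplacian and the dispersion relation are
$$-\Delta f(x)=\sum_vt(v)\big(f(x)-f(x+v)\big),\qquad \eps(p)=\sum_vt(v)(1-\cos v\cdot p).$$
We have $\eps(p)=p\cdot Mp+O(|p|^4)$, where
$$M=\frac12\sum_vt(v)\,vv^T>0,\qquad\text{and we put}\qquad m=\frac{\sqrt{\det M}}{|\det A|}.$$
For unit nearest neighbor hopping on $\Z^3$ one has $m=1$.

On symmetric functions of $N$ points of the torus $\Lambda_L=\Lambda/L\Lambda$ consider
$$H_N=-\sum_{i=1}^N\Delta_i+U\sum_{i<j}\delta_{x_i,x_j},\qquad 0<U\le\infty .$$
For $U=\infty$ this means the compression of the kinetic energy to functions that vanish when two points coincide. Let $E=E_0(N,L)$ be the lowest eigenvalue. Let $e_0(\rho)$ be the limit of $E/L^3$ as $L\to\infty$ and $N/L^3\to\rho$, whose existence is standard \cite{Ru}.

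We write $\int dp$ for the normalized integral over the Brillouin zone and set $h_\kappa=(\eps+\kappa^2)^{-1}$. Two constants $\gamma,\gamma_1$ are defined by the expansion (see the Appendix)
\begin{equation}\label{gamma}
\frac12\int h_\kappa\,dp=\gamma-\frac{\kappa}{8\pi m}+\gamma_1\kappa^2+o(\kappa^2),\qquad\kappa\downarrow0 .
\end{equation}
The scattering length $\fa$ is that of \cite{MNW}. We abbreviate
$$g=8\pi\fa=\frac1{U^{-1}+\gamma},\qquad W=\frac{4\pi}3-\sqrt3 .$$

The three-body scattering solution is
$$\varphi_3(x_1,x_2,x_3)=\mathbb E\exp\Big(-U\sum_{i<j}\int_0^\infty\delta_{X_i(u),X_j(u)}\,du\Big),$$
where the $X_i$ are independent random walks on $\Lambda$ with generator $\Delta$, started at $x_i$. For $U=\infty$ it is the probability that no two of them ever meet. Put $c_v=U\delta_{v,0}$ if $U<\infty$ and $c_v=2t(v)$ if $U=\infty$. With $\Phi(x)=\sum_vc_v\varphi_3(0,v,x)$, define
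\begin{equation}\label{ddef}
\fd=\lim_{\kappa\downarrow0}\Big[\big((-\Delta+\kappa^2)^{-1}\Phi\big)(0)-\frac{8\pi\fa}{\kappa^2}+\frac{16\pi\fa^2}{m\kappa}+\frac{16W\fa^3}{m^2}\ln\frac{\kappa\fa}m\Big].
\end{equation}
This number plays the role of Tan's three-body scattering hypervolume \cite{Tan}.

\begin{theorem}\label{main}
There is an absolute constant $C_\star$ with the following property. For all $\Lambda$ and $t$ as above and all $U\in(0,\infty]$, the limit \eqref{ddef} exists and is finite, and as $Y=\rho\fa^3/m^2\to0$,
\begin{equation}\label{expansion}
e_0(\rho)=4\pi\fa\rho^2\Big(1+\frac{128}{15\sqrt\pi}Y^{1/2}+8W\,Y\ln Y+\mathcal C\,Y+o(Y)\Big),\qquad
\mathcal C=C_\star+\frac{m^2}{\fa^3}\big(g^2\gamma_1-\fd\big).
\end{equation}
\end{theorem}

Here $t$ and $U$ are fixed as $\rho\to0$. The proof expresses $C_\star$ through convergent integrals of recursively defined functions, which we do not evaluate.

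All quantities in the theorem are unchanged if the sites are relabelled by $A^{-1}$. From now on we therefore take $\Lambda=\Z^3$. Momenta lie in $\R^3/2\pi\Z^3$, and $\eps(p)\asymp|p|^2$, where $|p|$ is the distance to $0$.

We work in finite volume, with $\rho=N/L^3$ small and $L\ge e^{1/\rho}$. It suffices to prove \eqref{expansion} for $E/L^3$ along every sequence of such systems with $\rho\to0$. The symbol $\int_p$ denotes $L^{-3}\sum_p$ over the dual torus. Each explicit function that we sum is bounded, together with its gradient, by a power of $1/\rho$, apart from a possible factor $1/\eps$ or $1/\sqrt\eps$. When such a factor is present we omit $p=0$. These sums differ from the corresponding integrals by less than any power of $\rho$, and we interchange the two without comment.

Let $\Psi\ge0$ be the ground state constructed in Section \ref{sec:stable}, normalized by $\sum\Psi=1$. Put $s(0)=1$ and
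$$1-s(p)=\frac1N\sum_{x_1,\dots,x_N}\Psi(x_1,\dots,x_N)\Big|\sum_je^{ip\cdot x_j}\Big|^2\quad(p\ne0),\qquad \mu=\frac{2E}N>0 .$$
Define the remainder $r$ by
\begin{equation}\label{rdef}
2\eps s=\mu\big((1-s)^2+r\big).
\end{equation}
Setting $r=0$ gives the lattice form of Lieb's simple equation. Our task is to determine $r$. Let
$$\jb p=(\mu+\eps(p))^{1/2},\qquad\ell=|\ln\rho|,\qquad\beta=\frac W{16\pi m},\qquad\alpha=\frac{g\beta}{2\pi^2m}=\frac{16W\fa^3}{g^2m^2}.$$

\begin{prop}\label{prop:small}
We have $|s|\le1$, $\rho=\mu/U+\int_ps$ and $\mu=g\rho(1+O(\rho^{1/2}))$. Moreover,
$$r(p)=\frac{2g\beta\mu}{\jb p}+r_1(p)+O(\ell^C\mu),\qquad|r_1(p)|\le\frac{C\mu^{3/2}}{\jb p^2}.$$
If $\rho\to0$ and $\mu^{-1/2}M^{1/2}p\to k\ne0$, then $m\,r_1(p)/(g\sqrt\mu)$ converges to a limit that depends only on $k$.
\end{prop}

The error $\ell^C\mu$ is too large at momenta of order one. These are handled by the second proposition.

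\begin{prop}\label{prop:large}
The limit \eqref{ddef} exists and is finite. For $\kappa=\rho^{1/50}$,
$$\frac12\int_ph_\kappa r=\mu\Big(\frac{\fd}{g^2}-2\gamma_1-\alpha\ln\frac{\kappa\fa}m+o(1)\Big).$$
\end{prop}

Constants $c,C>0$ may depend on $t$, on $U$ and on the number of arguments of the function being estimated. They never depend on $N$, $L$ or the values of those arguments.

\section{Stability of the ground state}\label{sec:stable}

\subsection{Polynomial representation of the Hamiltonian}
Identify a symmetric function $F$ of $n$ sites with the polynomial $\sum F(x_1,\dots,x_n)z_{x_1}\cdots z_{x_n}$ in the variables $(z_x)_{x\in\Lambda_L}$. Write $\partial_x=\partial/\partial z_x$, $\partial_f=\sum_xf_x\partial_x$, and $\partial_X=\partial_{x_1}\cdots\partial_{x_n}$ for $X=(x_1,\dots,x_n)$. For every particle number the Hamiltonian becomes
\begin{equation}\label{H}
H=\sum_x(-\Delta z)_x\partial_x+\frac12\sum_xz_x^2\cD_x,\qquad\cD_x=\sum_vc_v\partial_x\partial_{x+v}.
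\end{equation}
For $U=\infty$ it acts on multi-affine polynomials, and the second sum cancels exactly the terms with a square produced by the first. In both cases $\partial_x^2=U^{-1}\cD_x$ on the polynomials considered.

We call a homogeneous polynomial with nonnegative coefficients \emph{stable} if it vanishes identically or has no zero with all variables in the open upper half-plane. By homogeneity one may use the right half-plane instead. Stability is preserved by limits (Hurwitz) and by $\partial_x$ (Gauss--Lucas), and the elementary symmetric polynomials are stable; see \cite{COSW}.

\begin{lemma}\label{lem:flow}
For $u\ge0$ the operator $e^{-uH}$ preserves stability. This remains true for polynomials with additional variables on which $H$ does not act.
\end{lemma}

\begin{proof}
Let $U<\infty$. By Trotter's formula we may treat the terms of \eqref{H} separately. The kinetic term gives $Q(z)\mapsto Q(e^{u\Delta}z)$, which preserves stability because $e^{u\Delta}$ is a stochastic matrix.

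The interaction at $x$ gives $e^{-bn^2}e^{bn}$ with $n=z_x\partial_x$ and $b=uU/2$. The factor $e^{bn}$ rescales $z_x$. Let $Q\ne0$ be stable, and fix all variables except $\zeta=z_x$ in the upper half-plane. The zeros $\zeta_1,\dots,\zeta_d$ in $\zeta$ have $\operatorname{Im}\zeta_j\le0$. For $\lambda>\deg Q$ and $\operatorname{Im}\zeta>0$, the numbers
$$\frac{(\lambda+n)Q}{\zeta Q}=\frac\lambda\zeta+\sum_j\frac1{\zeta-\zeta_j},\qquad
\frac{\zeta(\lambda-n)Q}Q=(\lambda-d)\zeta+\sum_{\zeta_j\ne0}\frac1{\zeta^{-1}-\zeta_j^{-1}}$$
have strictly negative and strictly positive imaginary part, respectively. Hence $1-n^2/\lambda^2$ preserves stability, and so does $e^{-bn^2}=\lim_k(1-bn^2/k)^k$.

The case $U=\infty$ follows by letting $U\to\infty$ in the Feynman--Kac formula.
\end{proof}

Apply $e^{-u(H-E)}$ to the $N$-th elementary symmetric polynomial and let $u\to\infty$. The limit $P$ is nonzero by the Perron--Frobenius theorem. It is stable, satisfies $HP=EP$, and is invariant under translations and under $x\mapsto-x$. We take $\Psi$ to be the corresponding wave function.

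\subsection{Interlacing}
For a nonzero stable $Q$ put $\psi^Q_X=\partial_XQ/Q$, and let $\psi_X=\psi_X^P$. Factorizing $Q$ in $z_x$ shows that $\operatorname{Im}\psi_x^Q\le0$ if all variables lie in the upper half-plane, and that $\operatorname{Re}\psi^Q_x\ge0$ if they all lie in the right half-plane.

For nonzero stable $Q,R$ we write $Q\prec R$ if $R+z_*Q$ is stable, where $z_*$ is a new variable. Then $Q\prec z_xQ$, and $\partial_xR\prec R$ unless $\partial_xR=0$. By Lemma \ref{lem:flow} the relation $\prec$ is preserved by $e^{-uH}$.

\begin{lemma}\label{lem:inter}
Let $Q\prec R$ and $z\in[\frac12,\frac32]^{\Lambda_L}$. Then $\delta_x:=\psi_x^R(z)-\psi_x^Q(z)\ge0$ and $\sum_xz_x\delta_x=1$. For every $v\in\Lambda_L$,
\begin{equation}\label{trace}
\sum_x\big|\psi^R_{x,x+v}(z)-\psi^Q_{x,x+v}(z)\big|\le8\max_x\psi_x^Q(z).
\end{equation}
\end{lemma}

\begin{proof}
Let $n=\deg R$ and let $f$ be a vector with nonnegative entries. By stability,
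$$R(\zeta z+f)=R(z)\prod_{j=1}^n(\zeta+\lambda_j),\qquad Q(\zeta z+f)=Q(z)\prod_{j=1}^{n-1}(\zeta+\lambda_j')$$
with $\lambda_j,\lambda_j'\ge0$. The quotient $Q/R$ has nonpositive imaginary part for $\operatorname{Im}\zeta>0$. Hence the zeros interlace: $\lambda_1\ge\lambda_1'\ge\lambda_2\ge\dots\ge\lambda_n\ge\lambda_n':=0$.

By homogeneity $R(z+\eta f)=R(z)\prod(1+\eta\lambda_j)$, and likewise for $Q$. Thus
$$\delta_f:=\sum_xf_x\delta_x=\sum_j(\lambda_j-\lambda_j')\ge0 .$$
Euler's identity gives $\delta_z=1$. Next, telescoping gives
$$S(f):=\frac{\partial_f^2R}R-\frac{\partial_f^2Q}Q=2\sum_j(\lambda_j-\lambda_j')\Big(\sum_{k<j}\lambda_k'+\sum_{k>j}\lambda_k\Big).$$
Since $\lambda_k\le\lambda'_{k-1}$, it follows that $0\le S(f)\le2\delta_f\,\partial_fQ/Q$. Apply this to the unit vectors at $x$ and $y$ and to their sum. By polarization,
$$|\psi^R_{x,y}-\psi^Q_{x,y}|\le(\psi_x^Q+\psi_y^Q)(\delta_x+\delta_y).$$
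As $\sum_x\delta_x\le2$, this proves \eqref{trace}.
\end{proof}

Let $\one=(1,\dots,1)$. Translation invariance gives $\psi_x(\one)=\rho$. By the lemma, $\psi_x^Q(\one)\le\rho$ for every nonzero $Q=\partial_XP$.

An analytic function $h$ on the unit disc with $\operatorname{Re}h\ge0$ and $h(0)$ real satisfies $|h(\frac12)|\le3h(0)$. Taking $h(\eta)=\psi^Q_x(\one+2\eta(z-\one))$ gives $|\psi_x^Q(z)|\le3\psi_x^Q(\one)$ for complex $z$ with $\|z-\one\|_\infty\le\frac12$. Each nonzero $\psi_X$ is a product of $|X|$ such factors, so
\begin{equation}\label{harnack}
|\psi_X(z)|\le3^{|X|}\psi_X(\one)\le(3\rho)^{|X|},\qquad\|z-\one\|_\infty\le\tfrac12 .
\end{equation}

\subsection{Bounds on the cumulants}
Let $d_x=\cD_xP/P$. The eigenvalue equation reads
\begin{equation}\label{eigen}
\sum_x(-\Delta z)_x\psi_x(z)+\frac12\sum_xz_x^2d_x(z)=E .
\end{equation}
In particular $d_0(\one)=\mu\rho$. Let $\chi_p(x)=e^{ip\cdot x}$. For a tuple $\bp=(p_1,\dots,p_n)$ write $F[\bp]=\partial_{\chi_{p_1}}\cdots\partial_{\chi_{p_n}}F(\one)$, and define
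$$\sigma(\bp)=\frac{\psi_0[\bp]}\rho,\qquad\tau(\bp)=\frac{d_0[\bp]}{\mu\rho}.$$
These functions are symmetric, even and real, and $\sigma(\emptyset)=\tau(\emptyset)=1$. For a tuple $\bk=(k_1,\dots,k_n)$ with sum zero put $\ts(\bk)=N^{-1}(\ln P)[\bk]$. Translation invariance and differentiation of Euler's identity $\sum z_x\psi_x=N$ give
\begin{equation}\label{euler}
\sigma(\bk^i)=\ts(\bk),\qquad\sigma(\bk)=\ts(\bk,0)=-n\,\ts(\bk).
\end{equation}
Here and below superscripts indicate omitted entries. In particular $\sigma(p)=\ts(p,-p)=-s(p)$ and $\sigma(p,-p)=2s(p)$.

For a function of one momentum we use the norm
$$\|f\|_*=\max_x\Big|\int_qe^{-iq\cdot x}f(q)\Big| .$$

\begin{lemma}\label{lem:apriori}
We have $|s|\le1$ and $|\sigma(\bp)|+|\tau(\bp)|\le C$. For all $\bp$ and $k$,
\begin{equation}\label{star}
\|q\mapsto\tau(\bp,q)\|_*\le C\rho,\qquad\|q\mapsto\tau(\bp,q,k-q)\|_*\le\ell^C\rho .
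\end{equation}
\end{lemma}

\begin{proof}
With $\delta_x$ as in Lemma \ref{lem:inter} for $\partial_0P\prec P$ and $z=\one$, we have $\partial_x\psi_0(\one)=-\rho\delta_x$. So $s(p)=\sum\delta_xe^{ip\cdot x}$ and $|s|\le1$. The bounds on $\sigma$ and $\tau$ follow from \eqref{harnack} and Cauchy's estimates, since $\|\chi_p\|_\infty=1$.

The function $d_0$ is a positive combination of functions $F=Q/P$ with $Q=\partial_0\partial_vP\ne0$. It suffices to prove \eqref{star} with $F[\,\cdot\,]/F(\one)$ in place of $\tau$. The Fourier coefficients of $q\mapsto F[\bp,q]$ are $(\partial_xF)[\bp]$. On the polydisc of \eqref{harnack} we have $|\partial_xF|=|F(\psi^Q_x-\psi_x)|\le C\rho F(\one)$. This gives the first bound.

The Fourier coefficients of $q\mapsto F[\bp,q,k-q]$ are $\Xi_y[\bp]$, where
$$\Xi_y(z)=\int_qe^{-iq\cdot y}\,\partial_{\chi_q}\partial_{\chi_{k-q}}F(z)=\sum_xe^{ik\cdot x}\,\partial_x\partial_{x+y}F(z).$$
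The first expression shows that $|\Xi_y(z)|\le CF(\one)$ for complex $z$ with $\|z-\one\|_\infty\le\frac14$. For real $z$ in this set we use the second expression and the identity
$$\partial_x\partial_{x'}F=F\big[\psi^Q_{x,x'}-\psi_{x,x'}-\psi_x(\psi^Q_{x'}-\psi_{x'})-\psi_{x'}(\psi_x^Q-\psi_x)\big].$$
Lemma \ref{lem:inter}, applied to $Q\prec\partial_0P\prec P$, then gives the better bound $|\Xi_y(z)|\le C\rho F(\one)$.

Fix a real vector $f$ with $\|f\|_\infty\le\frac14$ and put $h(\eta)=\Xi_y(\one+\eta f)/F(\one)$. Then $|h|\le C$ on the unit disc and $|h|\le C\rho$ on its real diameter. In either half-disc, the harmonic measure of the semicircle seen from $\eta$ is at most $C|\eta|$. The two-constants theorem gives $|h(\eta)|\le C\rho^{1-C|\eta|}$. Cauchy's estimate on $|\eta|=1/\ell$ now yields $|h^{(n)}(0)|\le C\ell^n\rho$. Polarizing, and splitting each $\chi_{p_j}$ into real and imaginary parts, proves the second bound.
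\end{proof}

\section{Small momenta}\label{sec:small}

In this section we prove Proposition \ref{prop:small}. For a tuple $\bp$ put
$$\eps(\bp)=\sum_j\eps(p_j),\qquad\jb\bp=(\mu+\eps(\bp))^{1/2},\qquad w(\bp)=\frac{\mu}{\jb\bp^2}.$$
The weight $w$ decreases when entries are added, and $w(\bp)w(\bp')\le w(\bp,\bp')$.

\subsection{The hierarchy}
Differentiate \eqref{eigen} at $\one$ along a tuple $\bk$ with sum zero. Exactly one derivative must fall on $-\Delta z$, and at most two fall on $z_x^2$. This gives
\begin{equation}\label{E1}
\eps(\bk)\ts(\bk)=-\mu B(\bk),\qquad B(\bk):=\sum_{i<j}\tau(\bk^{ij})+\sum_i\tau(\bk^i)+\frac12\tau(\bk).
\end{equation}
Differentiating $U^{-1}d_0=\psi_0^2+\partial_0\psi_0$ along an arbitrary tuple $\bp$ gives
\begin{equation}\label{E2}
\frac\mu U\tau(\bp)=\rho\,\tau_0(\bp)+\int_q\sigma(\bp,q),\qquad\tau_0(\bp):=\sum_{I\subset\{1,\dots,n\}}\sigma(\bp_I)\sigma(\bp_{I^c}).
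\end{equation}
By \eqref{E1} and Lemma \ref{lem:apriori},
\begin{equation}\label{sw}
|\ts(\bk)|\le Cw(\bk),\qquad|\sigma(\bp)|+|\tau_0(\bp)|\le Cw(\bp).
\end{equation}
For $\bp=\emptyset$, equation \eqref{E2} is $\rho=\mu/U+\int_ps$. Hence $\rho\le C\mu+L^{-3}$. Also $\mu\le C\rho$ by \eqref{harnack}, so $\mu\asymp\rho$.

Note that $\tau_0(p)=-2s(p)$ and $\tau_0(p,-p)=4s(p)+2s(p)^2$. Comparing \eqref{rdef} with \eqref{E1} for $\bk=(p,-p)$, we find
\begin{equation}\label{rb}
r=2b_1+\tfrac12b_2,\qquad b_1(p):=(\tau-\tau_0)(p),\quad b_2(p):=(\tau-\tau_0)(p,-p).
\end{equation}

We now eliminate the integral in \eqref{E2}, as in the Skorniakov--Ter-Martirosian treatment of three particles \cite{STM}. Given $\bp$, let $K=\sum p_j$, with $p_j\in[-\pi,\pi]^3$, and $q'=-q-K$. Define
$$G(q)=\jb{\bp,q,q'}^{-2},\qquad\cA(q)=B(\bp,q,q')-\tau(\bp)-\ts(\bp,q,q').$$
Every term of $\cA$ has $q$ or $q'$ among its arguments. By \eqref{E1} we have $\sigma(\bp,q)=-\mu G(q)(\tau(\bp)+\cA(q))$. Therefore
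\begin{equation}\label{E3}
\Big(\frac1U+\int_qG\Big)\tau(\bp)=\frac\rho\mu\tau_0(\bp)-\int_qG\cA .
\end{equation}
The kernel $G$ is symmetric under $q\leftrightarrow q'$ and satisfies $c\le G\le C(\jb\bp^2+|q|^2)^{-1}$. Consequently
\begin{equation}\label{Gbounds}
\int_qG\,w(q)\le\frac{C\mu}{\jb\bp},\qquad\int_q\frac G{\jb q}\le C\ell .
\end{equation}
By Lemma \ref{lem:int} in the Appendix,
\begin{equation}\label{Gint}
\frac1U+\int_qG=\frac1g-\frac{\omega(\bp)}{8\pi m}+O(\jb\bp^2),\qquad\omega(\bp):=\Big(\frac12\jb\bp^2+\frac14K\cdot MK\Big)^{1/2}\asymp\jb\bp .
\end{equation}

\subsection{Factorization}
Let $\cA_0$ be obtained from $\cA$ by replacing every $\tau$ by $\tau_0$, and put
$$\Gamma(\bp)=\frac{\omega(\bp)}{8\pi m}\tau_0(\bp)-\int_qG\cA_0 .$$
By \eqref{sw} and \eqref{Gbounds}, $|\Gamma(\bp)|\le C\mu/\jb\bp$.

\begin{lemma}\label{lem:factor}
We have $\rho/\mu=1/g+O(\sqrt\mu)$. For every tuple $\bp$ we have $|\tau(\bp)|\le Cw(\bp)^{3/4}$ and
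\begin{equation}\label{factor}
\tau(\bp)-\tau_0(\bp)=g\big(\Gamma(\bp)-\Gamma(\emptyset)\tau_0(\bp)\big)+O(\ell^C\mu).
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{E3} three times, each time for tuples of all lengths.

\emph{Step 1.} The Fourier coefficients of $e^{-u\eps}$ form a probability distribution. Since
$$G(q)=\int_0^\infty e^{-u\jb\bp^2}e^{-u\eps(q)}e^{-u\eps(q+K)}\,du,$$
the Fourier coefficients of $G$ have absolute sum at most $\jb\bp^{-2}$. We also have $\|\cA\|_*\le\ell^C\mu$. For the $\tau$ terms this is \eqref{star}, and for the term $\ts$ it follows from $\int_qw(q)\le C\mu$. Hence $|\int_qG\cA|\le\ell^Cw(\bp)$. As $\int_qG\ge c$, equation \eqref{E3} gives $|\tau(\bp)|\le\ell^Cw(\bp)$.

\emph{Step 2.} By Step 1, $|\cA|\le\ell^C(w(q)+w(q'))$. So \eqref{E3}--\eqref{Gint} give
$$g^{-1}\tau(\bp)=(\rho/\mu)\tau_0(\bp)+O(\ell^C\mu/\jb\bp).$$
The case $\bp=\emptyset$ shows that $\rho/\mu=1/g+O(\ell^C\sqrt\mu)$. Therefore
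\begin{equation}\label{step2}
|\tau(\bp)-\tau_0(\bp)|\le\ell^C\mu/\jb\bp=\ell^C\mu^{1/4}\jb\bp^{1/2}w(\bp)^{3/4}.
\end{equation}
Together with \eqref{sw} this proves $|\tau|\le Cw^{3/4}$.

\emph{Step 3.} By \eqref{step2}, $|\cA-\cA_0|\le\ell^C\mu(\jb q^{-1}+\jb{q'}^{-1})$ and $\omega|\tau-\tau_0|\le\ell^C\mu$. By Step 1, $\jb\bp^2|\tau|\le\ell^C\mu$. So \eqref{E3}--\eqref{Gint} give
$$g^{-1}\tau(\bp)=(\rho/\mu)\tau_0(\bp)+\Gamma(\bp)+O(\ell^C\mu).$$
The case $\bp=\emptyset$ reads $\rho/\mu=1/g-\Gamma(\emptyset)+O(\ell^C\mu)$. Both remaining claims follow.
\end{proof}

Equation \eqref{E1} for $\bk=(p,-p)$ can be written as $2s=w\,(B+2s)$, and $B(p,-p)=1+O(w(p)^{3/4})$. Thus
\begin{equation}\label{sasym}
2s(p)=w(p)+O(w(p)^{7/4}),\qquad\tau_0(p,-p)=2w(p)+O(w(p)^{7/4}).
\end{equation}
If $\bk$ has at least three entries, then $\tau(\emptyset)$ does not occur in $B(\bk)$. From $\ts=-w\,(B-\ts)$ we then get
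\begin{equation}\label{gain}
|\ts(\bk)|\le Cw(\bk)\sum_jw(k_j)^{3/4}.
\end{equation}

\subsection{The coefficient of Wu's term}

\begin{lemma}\label{lem:wu}
Up to errors $O(\sqrt\mu\,w(p)+\mu)$ we have $\Gamma(p)=\beta\mu/\jb p$ and $\Gamma(p,-p)=0$.
\end{lemma}

\begin{proof}
For $|p|\le\sqrt\mu$ this follows from $|\Gamma|\le C\sqrt\mu$. Let $|p|\ge\sqrt\mu$. Call a function $f(q)$ negligible if $\int_qG|f|\le C\sqrt\mu\,w(p)$. The functions
\begin{equation}\label{negl}
w(p)w(q),\qquad w(q)^{7/4},\qquad w(p,q)\,w(k)^{3/4}\quad(k=p,\ q,\ p\pm q)
\end{equation}
are negligible. Indeed, their integrals against $G$ are bounded by constants times $w(p)\mu/\jb p$, $\mu^{3/2}\jb p^{-2}$ and $\mu^{7/4}\jb p^{-5/2}$, respectively. The same holds with $q'$ in place of $q$.

Let $\bp=(p)$. Expand $\cA_0-\tau_0(q)-\tau_0(q')$ using the definition of $\tau_0$. By \eqref{euler}, each term is either a bounded multiple of $\ts(p,q,q')$ or a multiple of a product of two of $s(p),s(q),s(q')$. Terms of the first kind are negligible by \eqref{gain}. Those of the second kind are negligible by \eqref{sw} and the inequality $w(q)w(q')\le Cw(p)(w(q)+w(q'))$. By \eqref{sasym}, $\cA_0=-w(q)-w(q')$ up to negligible terms.

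Let $\bp=(p,-p)$, so that $q'=-q$. Each term in the expansion of $\cA_0-\tau_0(q,-q)$ has an argument $\pm p$ and an argument $\pm q$. If no single factor has arguments of both kinds, the term is $O(w(p)w(q))$. Otherwise, by \eqref{euler}, it is a bounded multiple of $\ts(p,\pm q,-p\mp q)$ or of $\ts(p,-p,q,-q)$, and \eqref{gain} applies. So $\cA_0=2w(q)$ up to negligible terms.

Put $k=|M^{1/2}p|$. Up to a relative error $O(|p|^2+w(p))$ we have $\jb p=k$, $\omega(p)=\frac{\sqrt3}2k$ and $\omega(p,-p)=k$. By \eqref{sasym} and Lemma \ref{lem:int}, and up to the stated errors,
$$\Gamma(p)=-\frac{\sqrt3\,\mu}{16\pi mk}+\frac{2\mu}{24mk}=\frac{\beta\mu}k,\qquad\Gamma(p,-p)=\frac{2\mu}{8\pi mk}-\frac{2\mu}{8\pi mk}=0 .\qedhere$$
\end{proof}

Lemmas \ref{lem:factor} and \ref{lem:wu} give
\begin{equation}\label{b12}
b_1=\frac{g\beta\mu}{\jb p}+O(\sqrt\mu\,w+\ell^C\mu),\qquad b_2=O(\sqrt\mu\,w+\ell^C\mu).
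\end{equation}

\subsection{The scaling limit}
Consider a sequence of systems with $\rho\to0$. Call a sequence of tuples $\bp$ \emph{regular} if it has two properties. First, each rescaled entry $\mu^{-1/2}M^{1/2}p_j$ converges. Second, the sum of each subtuple is either identically zero or has a nonzero rescaled limit. Regularity passes to subtuples and to the completed tuple $(\bp,-\sum p_j)$. We call a limit \emph{universal} if it depends only on the limits of the rescaled entries, and in particular not on $t$ or $U$.

\begin{lemma}\label{lem:scale}
For regular $\bp$, both $\sigma(\bp)$ and $m\mu^{-1/2}\Gamma(\bp)$ have universal limits.
\end{lemma}

\begin{proof}
We treat $\ts(\bk)$, for regular $\bk$ with sum zero, by induction on the length $n$. We have $\ts(0)=1$, and an entry that is identically zero can be removed by \eqref{euler}. So assume that all entries have nonzero rescaled limits.

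For $n=2$ we use $r\to0$, which follows from \eqref{step2}. If $k$ is the rescaled limit of $p$, then by \eqref{rdef} $s(p)$ converges to the unique solution of $2|k|^2s=(1-s)^2$ in $[-1,1]$.

For $n\ge3$ replace $\tau$ by $\tau_0$ in \eqref{E1}, which changes $B$ by $o(1)$. By \eqref{euler}, the terms of $B$ that contain a factor $\sigma$ with at least $n-1$ arguments add up to $(2n-n-\sum_js(k_j))\ts(\bk)$. Hence
$$\sum_j\Big(\frac{\eps(k_j)}\mu+1-s(k_j)\Big)\ts(\bk)$$
equals, up to $o(1)$, a fixed polynomial in the values of $\sigma$ on subtuples of length at most $n-2$. The coefficient of $\ts(\bk)$ has a strictly positive universal limit. This completes the induction.

In $\int_qG\cA_0$ extend the summand to a step function and substitute $q=\sqrt\mu M^{-1/2}\xi$. The measure becomes $\mu^{3/2}d^3\xi/((2\pi)^3m)$. For all but finitely many $\xi$ the tuple $(\bp,q,q')$ is regular, so $\mu G\cA_0$ has a universal limit. By \eqref{sw} it is bounded along the sequence by a constant times $(1+|\xi|^2)^{-2}$. Dominated convergence proves the claim for $\Gamma$.
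\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Only the statements about $r$ remain. By \eqref{rb} and \eqref{b12} we can write $r-2g\beta\mu/\jb p=r_1+O(\ell^C\mu)$ with $|r_1|\le C\sqrt\mu\,w$. The convergence follows from \eqref{factor} and Lemma \ref{lem:scale}, because $\ell^C\sqrt\mu\to0$ and $m\beta$ is an absolute constant.
\end{proof}

\section{Large momenta}\label{sec:large}

We now prove Proposition \ref{prop:large} and then the theorem. At short distances we compare with the two- and three-body problems in position space.

\subsection{Evolution in imaginary time}
Put $Q_u=e^{-u(H-E)}Q$ and $\jb Q_u=Q_u(\one)/P(\one)$.

\begin{lemma}\label{lem:time}
Let $Q=\partial_XP$, or $Q=z_x\partial_XP$ with $x\in X$. For $0\le u\le1/\rho$,
$$0\le\jb Q_u\le C\rho^{|X|},\qquad\Big|\frac d{du}\jb Q_u\Big|\le C\rho^{|X|+1}.$$
\end{lemma}

\begin{proof}
Assume $Q\ne0$. The kinetic term of \eqref{H} vanishes at $\one$, so
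$$\frac d{du}\ln\jb Q_u=\frac12\sum_vc_v\sum_y\big(\psi_{y,y+v}(\one)-\psi^{Q_u}_{y,y+v}(\one)\big).$$
Since $P_u=P$, Lemma \ref{lem:flow} gives $(\partial_XP)_u\prec\dots\prec(\partial_{x_1}P)_u\prec P$ and $(\partial_XP)_u\prec(z_x\partial_XP)_u$. By Lemma \ref{lem:inter}, every polynomial $R$ in the first chain has $\psi^R_y(\one)\le\rho$. The right side of \eqref{trace} involves only the polynomial of lower degree. Applying it to each link therefore bounds the logarithmic derivative by $C\rho$. Finally, $\jb Q_0=\psi_X(\one)\le\rho^{|X|}$.
\end{proof}

Let $f_n(u;X)=\jb{\partial_XP}_u$ for $|X|=n$. Commuting $\partial_X$ through \eqref{H} in $\partial_X(H-E)P=0$ gives
\begin{equation}\label{fn}
\dot f_n=H_nf_n+J_n,\qquad J_n(u;X)=\sum_{j}\sum_vc_v\jb{z_{x_j}\partial_{x_j+v}\partial_XP}_u .
\end{equation}
For $U=\infty$ this is an equation on tuples of distinct points, and $f_n$ vanishes on all other tuples. By Lemma \ref{lem:time}, for $u\le1/\rho$,
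\begin{equation}\label{fnb}
\|\dot f_n\|_\infty+\|J_n\|_\infty\le C\rho^{n+1},\qquad\|\dot J_n\|_\infty\le C\rho^{n+2}.
\end{equation}
By the Feynman--Kac formula, the kernel of $e^{-uH_n}$ is nonnegative and bounded by the free kernel. In particular $e^{-uH_n}$ is a contraction in the supremum norm.

In the next two lemmas we assume $\frac14\rho^{1/50}\le\kappa\le\rho^{1/50}$. The Fourier coefficients of $h_\kappa$ are nonnegative and have sum $\kappa^{-2}$. Hence $|\int_ph_\kappa^jf|\le\kappa^{-2j}\|f\|_*$ for $j=1,2$.

\subsection{The two-body term}

\begin{lemma}\label{lem:two}
We have $|\int_ph_\kappa b_2|\le\ell^C\mu\kappa$.
\end{lemma}

\begin{proof}
Differentiate \eqref{fn} in $u$. Duhamel's formula and \eqref{fnb} give, for $T\le1/\rho$,
$$\|\dot f_2(0)-e^{-TH_2}\dot f_2(T)\|_\infty\le CT\rho^4 .$$
Write $H_2=\lambda(1-\Pi)$, where $\Pi$ is substochastic and $\lambda$ depends only on $t$ and $U$. If $\pi_j$ denote the Poisson weights with mean $\lambda T$, then $H_2e^{-TH_2}=\lambda\sum_j(\pi_j-\pi_{j-1})\Pi^j$. In the supremum norm this operator is bounded by $2\lambda\max_j\pi_j\le CT^{-1/2}$. Choosing $T=\rho^{-2/3}$ we obtain
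\begin{equation}\label{H2}
\|H_2\dot f_2(0)\|_\infty\le C(T^{-1/2}\rho^3+T\rho^4)\le C\rho^{10/3}.
\end{equation}

On the other hand, Leibniz' rule and translation invariance give, at $z=\one$,
$$\dot f_2(0;x,y)=E\psi_{x,y}-\frac1{2P}\sum_{x'}\partial_x\partial_y(d_{x'}P)=\text{const}-\frac{\mu\rho}2\int_pe^{ip\cdot(x-y)}\tau(p,-p).$$
For $x\ne y$ the operator $H_2$ acts as $-\Delta_x-\Delta_y$. By \eqref{H2}, all Fourier coefficients of $\eps(p)\tau(p,-p)$ except the one at the origin are $O(\rho^{4/3})$. By \eqref{sasym} we have $\eps(p)\tau_0(p,-p)=2\mu+O(\mu w^{3/4})$, and $\int_pw^{3/4}\le C\mu^{3/4}$. So there is a number $b$ such that $\|\eps b_2-b\|_*\le C\rho^{4/3}$.

To estimate $b$, test against $e^{-\eps/\eta^2}$ with $\eta=\rho^{1/15}$. Its Fourier coefficients have absolute sum $1$, and its integral is comparable to $\eta^3$. Using \eqref{b12} we get
$$|b|\le C\rho^{4/3}\eta^{-3}+C\mu^{3/2}+\ell^C\mu\eta^2 .$$
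Thus $\|\eps b_2\|_*\le\ell^C\rho^{17/15}$. Finally write $h_\kappa=\eps h_\kappa^2+\kappa^2h_\kappa^2$ and use \eqref{b12} for the second part:
$$\Big|\int_ph_\kappa b_2\Big|\le\ell^C\rho^{17/15}\kappa^{-4}+C\mu^{3/2}\kappa^{-1}+\ell^C\mu\kappa\le\ell^C\mu\kappa .\qedhere$$
\end{proof}

\subsection{The three-body term}
Define a function that does not depend on $N$ or $L$ by
$$\Theta(\kappa)=g^{-2}\big((-\Delta+\kappa^2)^{-1}(\Phi-g)\big)(0)+\int\frac{h_\kappa}\eps\,dp .$$

\begin{lemma}\label{lem:three}
We have $\int_ph_\kappa b_1=\mu\,\Theta(\kappa)+O(\mu\kappa)$.
\end{lemma}

\begin{proof}
Let $F=\rho^{-3}f_3(0)$ and $T=\rho^{-4/5}$. By \eqref{fn} and \eqref{fnb}, $\|H_3F\|_\infty\le C\rho$. Hence $\|F-e^{-TH_3}F\|_\infty\le C\rho^{1/5}$.

Write $F(x_1,x_2,x_3)=F'(x_1,x_2)F''(x_1,x_2,x_3)$, where
$$F'=\rho^{-1}\psi_{x_2}^{\partial_{x_1}P}(\one),\qquad F''=\rho^{-1}\psi_{x_3}^{\partial_{x_1}\partial_{x_2}P}(\one),$$
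and $F''=1$ if $\partial_{x_1}\partial_{x_2}P=0$. By Lemma \ref{lem:inter} both factors lie in $[0,1]$, and
$$\sum_{x_2}(1-F')=1/\rho,\qquad\sum_{x_3}(1-F'')\le2/\rho .$$
We have $1-F\le(1-F')+(1-F'')$, and the one-particle heat kernel is at most $CT^{-3/2}$. Therefore
$$0\le e^{-TH_3}(1-F)\le CT^{-3/2}\rho^{-1}=C\rho^{1/5}.$$

The function $e^{-TH_3}1$ is given by the formula defining $\varphi_3$, for walks on the torus run up to time $T$. On $\Z^3$, two walks are at the same site at some time after $T$ with probability at most $C\int_T^\infty u^{-3/2}du\le C\rho^{2/5}$. Walks started in $[-L/4,L/4]^3$ leave $(-L/2,L/2)^3$ before time $T$ with probability smaller than any power of $\rho$. For such starting points we conclude that $F=\varphi_3+O(\rho^{1/5})$.

Since $\rho=\mu/g+O(\mu^{3/2})$, it follows that for $x\in[-L/4,L/4]^3$
$$\int_pe^{-ip\cdot x}\tau(p)=\frac{\partial_xd_0(\one)}{\mu\rho}=\frac{\rho^2}\mu\sum_vc_vF(0,v,x)-\rho=\frac\mu{g^2}\big(\Phi(x)-g\big)+O(\rho^{6/5}).$$
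Sum this against the Fourier coefficients of $h_\kappa$. They decay exponentially on the scale $1/\kappa$, so the remaining $x$ and the periodization contribute less than any power of $\rho$. Finally, $b_1=\tau+2s$, and $\int_p|2s-\mu/\eps|\le C\mu^{3/2}$ by \eqref{sasym}. The total error is $O(\kappa^{-2}\rho^{6/5})$, which is $O(\mu\kappa)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $\kappa$ be small and $\kappa'\in[\kappa/2,\kappa]$. Choose any system with $\kappa\le\rho^{1/50}\le2\kappa$, and apply Lemma \ref{lem:three} to $\kappa$ and $\kappa'$. In the difference insert \eqref{b12}. We have $0\le h_{\kappa'}-h_\kappa\le C\kappa^2h_\kappa^2$ and $0\le\eps^{-1/2}-\jb p^{-1}\le\sqrt\mu/\eps$. Together with \eqref{dos} this gives
$$\Theta(\kappa')-\Theta(\kappa)=g\beta\int\frac{h_{\kappa'}-h_\kappa}{\sqrt\eps}\,dp+O(\ell^C\kappa)=\alpha\ln\frac\kappa{\kappa'}+O(\kappa^{1/2}).$$
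The errors are summable over dyadic $\kappa$, so $\Theta(\kappa)+\alpha\ln\kappa$ has a finite limit as $\kappa\downarrow0$. By \eqref{gamma},
$$\int\frac{h_\kappa}\eps\,dp=\frac1{\kappa^2}\Big(2\gamma-\int h_\kappa\,dp\Big)=\frac1{4\pi m\kappa}-2\gamma_1+o(1).$$
Hence the limit \eqref{ddef} exists, and $\Theta(\kappa)=\fd/g^2-2\gamma_1-\alpha\ln(\kappa\fa/m)+o(1)$. The proposition now follows from \eqref{rb} and Lemmas \ref{lem:two} and \ref{lem:three}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
We evaluate the right side of $\rho=\mu/U+\int_ps$. Below, $c_1,c_2,c_3$ are absolute real constants.

\emph{Step 1.} The solution in $(0,1]$ of $2\eps s_0=\mu(1-s_0)^2$ is
$$s_0=1+x-\sqrt{x^2+2x}=\frac1{2(1+x)}+O\big((1+x)^{-3}\big),\qquad x=\eps/\mu .$$
Elementary integration gives
$$\int_0^\infty\sqrt x\Big(s_0-\frac1{2(1+x)}\Big)dx=\frac\pi2-\frac{16\sqrt2}{15}.$$
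Apply \eqref{gamma} with $\kappa^2=\mu$ to the term $1/(2(1+x))$, and \eqref{dos} to the rest. The result is
\begin{equation}\label{s0}
\int_ps_0=\gamma\mu-\frac{4\sqrt2}{15\pi^2m}\mu^{3/2}+\gamma_1\mu^2+o(\mu^2).
\end{equation}

\emph{Step 2.} We have $s(0)=s_0(0)$. For $p\ne0$, equation \eqref{rdef} gives $s-s_0=\mu r/D$, where
$$D=2\eps+\mu(2-s-s_0),\qquad2\eps\le D\le2\eps+3\mu .$$
Let $\kappa=\rho^{1/50}$ and write $1/D=\frac12h_\kappa+\Omega$. Then $0\le\Omega\le\kappa^2h_\kappa/(2\eps)$, so $\int_p\Omega\le C\kappa$. By Proposition \ref{prop:small},
\begin{equation}\label{split}
\int_pr\Omega=g\beta\mu\int_p\frac1{\jb p}\Big(\frac1{\jb p^2}-h_\kappa\Big)+\int_p\Big[r_1\Omega+\frac{g\beta\mu}{\jb p}\Big(\frac2D-\frac1{\jb p^2}\Big)\Big]+O(\ell^C\mu\kappa).
\end{equation}
In the first integral we may replace $h_\kappa/\jb p$ by $h_\kappa/\sqrt\eps$, at a cost $O(\sqrt\mu/\kappa^2)$. By \eqref{dos} the first term is then
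$$\alpha\mu\int_0^\infty\Big(\frac{k^2}{(k^2+\mu)^{3/2}}-\frac k{k^2+\kappa^2}\Big)dk+o(\mu)=\alpha\mu\Big(\ln\frac{2\kappa}{\sqrt\mu}-1\Big)+o(\mu).$$

In the second integral pass to step functions and put $k=\mu^{-1/2}M^{1/2}p$. The integrand, multiplied by $m\sqrt\mu/g$, is bounded by $C|k|^{-2}(1+|k|^2)^{-1}$. It has a universal pointwise limit, by Proposition \ref{prop:small}, Lemma \ref{lem:scale} and $\mu h_\kappa\to0$. By dominated convergence the second term of \eqref{split} is $c_1g\mu/m^2+o(\mu)$.

Now add Proposition \ref{prop:large}. The logarithms of $\kappa$ cancel, and $\alpha$ is an absolute multiple of $g/m^2$. We obtain
\begin{equation}\label{s1}
\int_p(s-s_0)=\mu^2\Big(\frac\fd{g^2}-2\gamma_1-\frac\alpha2\ln\frac{\mu\fa^2}{m^2}+c_2\frac g{m^2}+o(1)\Big).
\end{equation}

\emph{Step 3.} Put $y=\mu/(g\rho)=1+O(\sqrt Y)$. Then $E/L^3=4\pi\fa\rho^2y$, and
$$\frac{\mu\fa^2}{m^2}=8\pi yY,\qquad\frac{g^2\rho\alpha}2=8WY,\qquad\frac{4\sqrt2\,g^{3/2}\rho^{1/2}}{15\pi^2m}=b\sqrt Y,\quad b:=\frac{128}{15\sqrt\pi}.$$
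Insert \eqref{s0} and \eqref{s1} into $\rho=\mu/U+\int_ps$ and divide by $\rho$:
$$1=y-b\sqrt Y\,y^{3/2}+Y\Big(\frac{m^2}{\fa^3}(\fd-g^2\gamma_1)-8W\ln Y+c_3\Big)+o(Y).$$
This first gives $y=1+b\sqrt Y+O(Y|\ln Y|)$. Substituting that into $y^{3/2}$ yields \eqref{expansion} with $C_\star=\frac32b^2-c_3$.
\end{proof}

\appendix
\section{Lattice integrals}

Let $\nu$ be the distribution of $\eps$ under $dp$, and let $\nu_0(du)=(4\pi^2m)^{-1}\sqrt u\,du$ on $(0,\infty)$. The function $\eps$ is analytic and even, and it vanishes only at $0$. Polar coordinates for $M^{1/2}p$ therefore give
\begin{equation}\label{dos}
\nu(du)=(1+O(u))\,\nu_0(du)\qquad\text{for small }u .
\end{equation}
In particular $\int u^{-2}|\nu-\nu_0|(du)<\infty$. With $\gamma=\int dp/(2\eps)$ we have
$$\gamma-\frac12\int h_\kappa\,dp=\frac{\kappa^2}2\int\frac{\nu(du)}{u(u+\kappa^2)}=\frac\kappa{8\pi m}+\frac{\kappa^2}2\int\frac{(\nu-\nu_0)(du)}{u(u+\kappa^2)}.$$
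This proves \eqref{gamma} with $\gamma_1=-\frac12\int u^{-2}(\nu-\nu_0)(du)$. The last term is $O(\kappa^2)$ for all $\kappa>0$.

\begin{lemma}\label{lem:int}
Formula \eqref{Gint} holds. Moreover, let $|p|\ge\sqrt\mu$ and $k=|M^{1/2}p|$. Up to errors $O(\sqrt\mu\,w(p)+\mu)$,
$$\int_qG\,w(q)=\frac\mu{24mk}\quad\text{for }\bp=(p),\qquad\int_qG\,w(q)=\frac\mu{8\pi mk}\quad\text{for }\bp=(p,-p).$$
\end{lemma}

\begin{proof}
Pass to the integral and substitute $q=\xi-K/2$. We have
$$\eps(q)+\eps(q')=2\eps(\xi)+2\sum_vt(v)\cos(v\cdot\xi)\Big(1-\cos\frac{v\cdot K}2\Big).$$
Hence $1/G=2(\eps(\xi)+\omega^2)+O(\omega^2(|\xi|^2+\omega^2))$. Both $1/G$ and $\eps(\xi)+\omega^2$ are comparable to $|\xi|^2+\omega^2$. It follows that $\int G\,dq=\frac12\int h_\omega\,dp+O(\omega^2)$, which gives \eqref{Gint}.

For the second claim, replace $\eps$ by its quadratic part and the Brillouin zone by $\R^3$. For small $p$ and $q$ the relative error in the integrand is $O(|p|^2+|q|^2)$, and the other regions contribute $O(\mu)$ to both integrals. So this step costs $O(\mu)$. Removing $\mu$ from the two denominators then costs $O(\mu^{3/2}|p|^{-2})$. After the change of variables by $M^{1/2}$ we are left with $\mu/m$ times
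$$\int_{\R^3}\frac{d^3\xi}{(2\pi)^3}\,\frac1{2|\xi|^2(|\xi+\eta|^2+\lambda^2)}=\frac1{8\pi}\int_0^\infty e^{-\lambda x}\,\frac{\sin|\eta|x}{|\eta|x}\,dx=\frac{\arctan(|\eta|/\lambda)}{8\pi|\eta|},$$
by Plancherel's theorem. For $\bp=(p)$ we have $|\eta|=k/2$ and $\lambda=\sqrt3k/2$, which gives $1/(24k)$. For $\bp=(p,-p)$ we have $\eta=0$ and $\lambda=k$, which gives $1/(8\pi k)$.
\end{proof}

\end{document}
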